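# On the Subspace Theorem with targets produced by Euclid's algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schmidt Subspace Theorem propagates through its own cases of equality. If it holds for linear forms with coefficients in a field of sequences, then it still holds after adjoining any point at which it is sharp, with no smallness condition on the heights. In particular, the theorems of Roth and Schmidt hold, with their usual exponents, for moving targets obtained from power sums by any fixed number of rational operations, integer parts and passages to convergents. One application is a form of Pourchet's theorem for arbitrary algorithms: no fixed formula in exponentials and integer parts gives the inverse of $3^n$ modulo $2^n$ for infinitely many $n$.

**Introduction.** By a theorem of Pourchet, if $a,b>1$ are coprime integers, the number of steps of Euclid's algorithm on $a^n,b^n$ tends to infinity with $n$. Corvaja and Zannier [CZ1] extended this to the ring $\mathcal E$ of power sums $c_1a_1^n+\dots+c_ra_r^n$ with rational coefficients and positive integer roots. Their tool is a lower bound $q^{-k}e^{-\epsilon n}$ for $|\alpha(n)/\beta(n)-p/q|$, with $k$ depending on $\alpha,\beta\in\mathcal E$. In their Remark (v) they ask whether Roth's exponent $2$ can be reached.

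This is a question on *moving targets*. The general theorems of Vojta [V] and Ru–Vojta [RV] have the right exponents, but require the height of the target to be negligible compared with that of the approximation. The results which go further rely on an explicit expression of the target through $S$-units. Thus [Ma], [CZ3], [KMN] treat approximations with subexponential denominators, [FH] treats algebraic functions of power sums with an exponent depending on the data, and [BCZ], [L], [GW] bound greatest common divisors.

Such an expression is lost after a single division with remainder. The integer $\lfloor(3/2)^n\rfloor$ has exponential size and no apparent multiplicative structure, and the same goes for the terms of an intermediate convergent to $(3/2)^n$. However, these integers satisfy Dirichlet's inequality, so the Subspace Theorem is sharp at them. We shall show that this alone allows them to serve as coefficients in a new Subspace Theorem, and that the process may be repeated.

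Let $K\subset\mathbf C$ be a finite Galois extension of $\mathbf Q$, with group $G$. Its absolute values are normalized so that $H(\mathbf y)=\prod_v|\mathbf y|_v$ is the absolute Weil height, where $|\mathbf y|_v=\max|y_i|_v$. We put $h=\log H$.

A *chain* is a finite list $\mathbf x=(x_1,\dots,x_r)$ of sequences in $K$, defined on an infinite set of positive integers $n$, of height $h(x_i(n))=O(n)$, and built as follows. We start with sequences which take their values in a finitely generated subgroup of $K^*$ and are permuted by $G$. We then perform finitely many *steps*.

In a step we choose linear forms $\Lambda_1,\dots,\Lambda_m$ in $m\ge2$ variables, whose coefficients are rational functions over $K$ of the terms already listed. Their specializations $\Lambda_{i,n}$ must be defined, real and independent. We then append the coordinates of any primitive vectors $\mathbf y(n)\in\mathbf Z^m$ satisfying Minkowski's inequality
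$$|\Lambda_{1,n}(\mathbf y(n))\cdots\Lambda_{m,n}(\mathbf y(n))|\le|\det(\Lambda_{1,n},\dots,\Lambda_{m,n})|.\tag1$$
If $m\ge3$ we also require nondegeneracy: for each linear form $M$ with coefficients polynomial in the earlier terms, there are only finitely many $n$ with $M_n\ne0$ and $M_n(\mathbf y(n))=0$.

For instance, (1) includes the inequality $q|q\xi(n)-p|\le1$. So a step may append the integer part of a number $\xi(n)$ already constructed, or any of its convergents, chosen arbitrarily for each $n$ subject to $\log q=O(n)$. Greatest common divisors and modular inverses arise in this way.

**Theorem 1.** *Let $\mathbf x$ be a chain and $S$ a finite set of places of $K$. For $v\in S$ let $L_{v1},\dots,L_{vm}$ be linear forms in $m$ variables with coefficients in $K(X_1,\dots,X_r)$, whose specializations at $\mathbf x(n)$ are defined and have determinant $\Delta_v(n)\neq0$. Let $\epsilon>0$. Then there are finitely many linear forms $M_1,\dots,M_N$ with coefficients in $K[X_1,\dots,X_r]$ such that, for all large $n$, every nonzero solution $\mathbf y\in K^m$ of*
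$$\prod_{v\in S}\prod_{i=1}^m\frac{|L_{vi,n}(\mathbf y)|_v}{|\mathbf y|_v}\le H(\mathbf y)^{-m-\epsilon}\,e^{-\epsilon n}\prod_{v\in S}|\Delta_v(n)|_v\tag2$$
*satisfies $M_{j,n}(\mathbf y)=0$ for some $j$ with $M_{j,n}\ne0$.*

**Corollary 1.** *Let $\xi(n)$ be real and given by a rational function of a chain $\mathbf x$, and let $\epsilon>0$. There are finitely many rational functions $R_j$ such that, for large $n$, every fraction with*
$$\left|\xi(n)-\frac pq\right|\le q^{-2-\epsilon}e^{-\epsilon n}$$
*equals one of the $R_j(\mathbf x(n))$.*

The question in [CZ1] concerns chains with no step at all. The remaining corollaries use the steps in an essential way.

A *bracket expression* is a sequence obtained from algebraic constants and progressions $a^n$, with nonzero algebraic *roots* $a$, by finitely many rational operations and integer parts of real quantities. We consider it on an infinite set of $n$ where these operations make sense.

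**Corollary 2.** *Let $\varphi$ be a bracket expression with nonzero values.*

*(i) Every limit point of $|\varphi(n)|^{1/n}$ equals $|a|$ for some $a$ in the group generated by the roots and their conjugates.*

*(ii) Suppose that the constants and the roots are rational. If $\xi$ is an irrational algebraic number and $\epsilon>0$, then $|\varphi(n)-\xi|>e^{-\epsilon n}$ for all large $n$.*

Part (i) applies in particular to the distance from a real bracket expression to the nearest integer. Part (ii) says that a bounded number of operations on rational powers never produces $\epsilon n$ digits of $\sqrt2$ for infinitely many $n$.

**Corollary 3.** *Let $\alpha,\beta\in\mathcal E$ be nonzero and integer-valued. There exist bracket expressions $\varphi,\psi$ such that*
$$\varphi(n),\psi(n)\in\mathbf Z,\qquad\varphi(n)\alpha(n)+\psi(n)\beta(n)=\gcd(\alpha(n),\beta(n))$$
*for infinitely many $n$ if and only if the ideal $(\alpha,\beta)$ of $\mathcal E$ is principal.*

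The ideal is not principal for $(a^n,b^n)$ with coprime $a,b>1$, nor for $(a^n-1,b^n-1)$ with multiplicatively independent $a,b$. Hence Pourchet's theorem and [CZ1, Cor. 3] hold for every algorithm which finds Bézout coefficients by rational operations, integer parts and comparisons. (A run of bounded length can follow only finitely many branches.)

The criterion differs from the one for Euclid's algorithm. We have $(1-6^n)(1+6^n)+9^n4^n=1$, whereas the length of the continued fraction for $(1+6^n)/4^n$ tends to infinity by [CZ1]. Lower bounds for general algorithms, with explicit rates but for inputs chosen for the purpose, are given in [MST] and [DM].

**Corollary 4.** *Let $\xi$ be a real irrational algebraic number, $b\ge2$ an integer and $\epsilon>0$. For large $n$, all the partial quotients of $\lfloor b^n\xi\rfloor/b^n$ are at most $e^{\epsilon n}$.*

Roth's theorem gives this only for the first half of the expansion, where the denominators are below about $b^{n/2}$.

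All these results come from one principle, for which we need some notation. Fix a finite set $S$ of places containing the archimedean ones, a function $T=T(n)\to\infty$, and a nonprincipal ultrafilter on $\mathbf N$, along which all limits are taken. The sequences in $K$ of height $O(T)$, modulo the ultrafilter, form a field $\mathbf K\supset K$. For $a_1,\dots,a_l\in\mathbf K$ put
$$\nu_v(a_1,\dots,a_l)=\lim\frac1T\log\max_i|a_i|_v\quad(v\in S),\qquad\nu_0(a_1,\dots,a_l)=\lim\frac1T\sum_{w\notin S}\log\max_i|a_i|_w .$$

Let $F$ be a field with $K\subset F\subset\mathbf K$. A *system* over $F$ is an $F$-vector space $U$ of finite dimension $m\ge1$, together with finite generating families $B_v$ for $v\in S\cup\{0\}$ and real *weights* $c_v(b)$ for $v\in S$, $b\in B_v$. A *point* of $U$ is a nonzero $F$-linear map $x:U\to\mathbf K$. We set
$$\operatorname{ht}(x)=\sum_{v\in S}\max_{b\in B_v}\big(\nu_v(x(b))-c_v(b)\big)+\nu_0(x(B_0)),$$
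$$\deg U=\sum_{v\in S}\min_{I\subset B_v}\Big(\sum_{b\in I}c_v(b)-\nu_v(\det I)\Big)-\nu_0(\det I: I\subset B_0).$$
Here $I$ runs over the subfamilies which are bases, and determinants are computed in one fixed basis of $U$. By the product formula, the choice of this basis is irrelevant, and $\operatorname{ht}(ax)=\operatorname{ht}(x)$ for $a\in\mathbf K^*$.

We call $F$ a *Schmidt field* if
$$\deg U+m\operatorname{ht}(x)\ge0\tag3$$
for every system $U$ over $F$ and every injective point $x$. When all the $B_v$ are bases, this is the Subspace Theorem for forms with coefficients in $F$.

**Theorem 2.** *The field $K$ is a Schmidt field. Moreover, let $F$ be a Schmidt field.*

*(i) Every algebraic extension of $F$ inside $\mathbf K$ is a Schmidt field.*

*(ii) If equality holds in (3) for a system over $F$ and an injective point $x$, then the ratios $x(a)/x(b)$ generate over $F$ a Schmidt field.*

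**Remarks.** (i) An element $t\notin F$ of height $o(T)$ gives the case of equality $x=(1,t)$. So the usual small moving targets are the simplest instance of Theorem 2(ii).

(ii) Several ingredients of the proof are known. Multiplication by all the monomials of large degree in the coefficients is Steinmetz's device [St], used in arithmetic in [V], [RV], [CZ2]. The exterior powers in Lemma 2 go back to Schmidt, and the use of degrees to [FW]. Fields like $\mathbf K$ are studied in [BDHS]. Perturbing a case of equality recalls the variational principle of [SUZ]. The main point here is that, in a case of equality, the monomials cost nothing even though their Weil heights are large.

**Proofs.** We use two deep results. One is Minkowski's second theorem over number fields ([BV], [BG, App. C]). The other is the following theorem of Schmidt and Schlickewei (see [BG, Ch. 7]).

**Subspace Theorem.** *For $v\in S$ let $L_{v1},\dots,L_{vm}$ be independent linear forms over $K$ in $m\ge2$ variables, and let $\epsilon>0$. The nonzero $\mathbf y\in K^m$ with $\prod_{v\in S}\prod_i(|L_{vi}(\mathbf y)|_v/|\mathbf y|_v)\le H(\mathbf y)^{-m-\epsilon}$ lie in finitely many proper subspaces.*

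We first attach norms to a system $U$. Choose a basis of $U$ and represent all coordinates by sequences. For a place $w\notin S$ put $B_w=B_0$ and $c_w=0$. For almost all $n$ and all places $w$ we get a norm on $K_w^m$,
$$\|s\|_w=\min\Big\{\max_b|a_b|_we^{c_w(b)T}:\ s=\sum_{b\in B_w}a_bb,\ a_b\in K_w\Big\}.$$
For nonzero $s\in\mathbf K\otimes_FU$ we put $\operatorname{ht}(s)=\lim T^{-1}\sum_w\log\|s\|_w$.

These norms induce norms, hence heights, on subspaces, quotients, duals and exterior powers over $\mathbf K$. The *degree* of such a space is the height of a generator of its top exterior power. The degree of $\mathbf K\otimes U$ is $\deg U$. The dual of $\mathbf K\otimes U$ is the space of points, with the height already defined, and has degree $-\deg U$. Degrees are additive with respect to a subspace and its quotient. At archimedean places the corresponding local statements hold up to factors bounded independently of $n$, which vanish in the limit and will be ignored.

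**Lemma 1.** *In any of these spaces, the sum of the heights of the vectors of a basis is at least the degree, and equality holds for some basis, which we call reduced. If $s_1,\dots,s_m$ is reduced, then $\operatorname{ht}(\sum a_is_i)\ge\operatorname{ht}(s_j)$ whenever $a_j\ne0$. The dual basis is reduced, with heights $-\operatorname{ht}(s_i)$. The products $s_{i_1}\wedge\dots\wedge s_{i_p}$ form a reduced basis of the $p$-th exterior power, with heights $\sum_j\operatorname{ht}(s_{i_j})$.*

*Proof.* The inequality is Hadamard's. Minkowski's second theorem gives, for each $n$, a basis for which equality holds up to $O(1)$. The norms differ from the standard ones by $O(T)$ in total, on the logarithmic scale. So the vectors obtained have Weil height $O(T)$, and define vectors over $\mathbf K$ once a coordinate is normalized to $1$.

For the second assertion, apply Hadamard's inequality after replacing $s_j$ by $\sum a_is_i$. For the last two, Hadamard's inequality gives the stated heights as upper bounds, and these bounds add up to the degree. $\square$

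**Lemma 2.** *A field $F$ is a Schmidt field if and only if*
$$\operatorname{ht}(s)+\operatorname{ht}(x)\ge0\tag4$$
*for every system $U$ over $F$, every injective point $x$ and every nonzero $s\in\mathbf K\otimes_FU$.*

*Proof.* Summing (4) over a reduced basis gives (3).

Conversely, let $F$ be a Schmidt field, and let $x_1,\dots,x_m$ be a reduced basis of points, with heights $\lambda_1\le\dots\le\lambda_m$. By Lemma 1 we have $\operatorname{ht}(s)\ge-\lambda_m$, so it suffices to prove that $\lambda_m\le\operatorname{ht}(x)$. If this fails, then $\lambda_p\le\operatorname{ht}(x)<\lambda_{p+1}$ for some $1\le p<m$, and $x$ lies in $W=\langle x_1,\dots,x_p\rangle$.

Make $\bigwedge^pU$ a system by taking exterior products of generators and adding their weights. Its point $\omega=x_1\wedge\dots\wedge x_p$ has height $\lambda=\lambda_1+\dots+\lambda_p$. By Lemma 1, every point not proportional to $\omega$ has height at least $\lambda+\gamma$, where $\gamma=\lambda_{p+1}-\lambda_p>0$.

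Let $U'$ be the quotient system $\bigwedge^pU/\ker\omega$, of dimension $l$. Its points are points of $\bigwedge^pU$, with the same heights. Taking a reduced basis of them, we find $-\deg U'\ge l\lambda+(l-1)\gamma$. But $\omega$ is injective on $U'$, so (3) gives $-\deg U'\le l\lambda$. Hence $l=1$, which means that $W$ is defined over $F$. Some nonzero element of $U$ is then annihilated by $W$, in particular by $x$. This is a contradiction. $\square$

An injective point identifies $U$ with a subspace of $\mathbf K$, and we shall often make this identification. If $U,V\subset\mathbf K$ are systems over $F$, the span $UV$ of the products is a system: the generators are multiplied and their weights added. The height of the inclusion of $UV$ is the sum of those for $U$ and $V$. The local norms are submultiplicative for the product in $\mathbf K\otimes_F\mathbf K$.

*Proof of Theorem 2.* Let $U$ be a system over $K$. For $m=1$, (3) is the product formula. For $m\ge2$, choose in each $B_v$, $v\in S$, a basis attaining the minimum in $\deg U$, and apply the Subspace Theorem to these forms. An injective point avoids the exceptional subspaces for almost all $n$. Hence the left side of (3) is at least $-\epsilon\lim h(x)/T$ for every $\epsilon>0$, and $K$ is a Schmidt field.

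(i) A directed union of Schmidt fields is a Schmidt field, so we may consider a finite extension $F'/F$. Let $(\omega_a)$ be a basis and $(\omega_a^*)$ the dual basis for the trace. Let $U\subset\mathbf K$ be a system over $F'$, whose inclusion has height $\eta$.

Regard $U$ as a system over $F$, with generators $\omega_ab$ of weight $c_v(b)$. The inclusion then has height $\eta+C_1$, where $C_1$ depends only on $(\omega_a)$. The element $\sum\omega_a^*\otimes\omega_a$ is the separability idempotent of $F'\otimes_FF'$. Therefore
$$\mathbf K\otimes_{F'}U\to\mathbf K\otimes_FU,\qquad c\otimes b\mapsto\sum_ac\,\omega_a^*\otimes\omega_ab$$
is well defined and is a section of the natural projection. It raises heights by at most a constant $C_2$ depending only on $(\omega^*_a)$. So Lemma 2 for $F$ gives
$$\operatorname{ht}(s)+\eta\ge-C_1-C_2$$
for all nonzero $s\in\mathbf K\otimes_{F'}U$.

The constants do not depend on $U$. In characteristic zero the ring $\mathbf K\otimes_{F'}\mathbf K$ is reduced, so $s^d\ne0$, and we may apply the inequality to $U^d$ and $s^d$. We get $d(\operatorname{ht}(s)+\eta)\ge-C_1-C_2$ for all $d$, whence (4).

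(ii) Call $V$ the system giving equality and $F'$ the field generated by the ratios. After rescaling the point and shifting the weights at one place, we may assume that $1\in V\subset F'$, that the point is the inclusion, and that its height and $\deg V$ are both $0$. By Lemmas 1 and 2, $\mathbf K\otimes_FV$ has a basis of vectors of height $0$.

Let $F_1$ be the algebraic closure of $F$ in $F'$, a Schmidt field by (i). With the same generators and weights, $F_1V$ is a system over $F_1$. The space $\mathbf K\otimes_{F_1}F_1V$ is a quotient of $\mathbf K\otimes_FV$, so it is spanned by vectors of height $\le0$ and has degree $\le0$. By (3) we again have a case of equality. Thus we may assume that $F$ is algebraically closed in $F'$.

Then $\mathcal A=\mathbf K\otimes_FF'$ is a Noetherian domain. Let $\mathfrak m$ be the kernel of the multiplication map $\mathcal A\to\mathbf K$. By Krull's theorem, each nonzero $f\in\mathcal A$ has a finite *order*, the largest $j$ with $f\in\mathfrak m^j$.

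Put $N_d=\dim_FV^d$. This is a polynomial in $d$ for large $d$, so $N_{d+c}/N_d\to1$ for fixed $c$. The inclusion of $V^d$ has height $0$, so $\deg V^d\ge0$.

*Claim. The space $\mathbf K\otimes V^d$ has a basis $f_1,\dots,f_{N_d}$ of vectors of height $\le0$, with nondecreasing orders, such that those of any given order $j$ are linearly independent in $\mathfrak m^j/\mathfrak m^{j+1}$.*

Let $k\subset\mathbf K$ be the field of elements of height $o(T)$. Call a vector *bounded* if $\sum_w\log^+\|s\|_w=o(T)$. Products and $k$-linear combinations of bounded vectors are bounded, and a nonzero bounded vector has height $\le0$. By the finiteness of the class number and Dirichlet's unit theorem, every vector of height $0$ has a bounded multiple by an element of $\mathbf K^*$.

The quotient of $\mathbf K\otimes V$ by the hyperplane $\mathfrak m\cap(\mathbf K\otimes V)$ is dual to the line spanned by the inclusion, so it has degree $0$. Hence the hyperplane has degree $0$ too. By (4), the vectors of a reduced basis of it have height $0$. We thus obtain a bounded basis $z_0,\dots,z_l$ of $\mathbf K\otimes V$ with $z_0\notin\mathfrak m$ and $z_1,\dots,z_l\in\mathfrak m$.

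Choose a basis of $\mathbf K\otimes V^d$ among the monomials of degree $d$ in the $z_i$, and let $\Omega$ be its exterior product. Then $\Omega$ is bounded and has height $\deg V^d\ge0$. Therefore $\sum_w\big|\log\|\Omega\|_w\big|=o(T)$. If $a$ is a coordinate of another monomial in this basis, then $a\Omega$ is also an exterior product of monomials, hence bounded. It follows that $a\in k$.

This holds for every $d$. So the ideal $J\subset\mathbf K[Y_1,\dots,Y_l]$ of relations among $z_1/z_0,\dots,z_l/z_0$ is spanned by polynomials over $k$. Every element of $F'$ is a ratio of two elements of some $V^d$, and therefore $\mathcal A_{\mathfrak m}$ is the local ring of $\mathbf K[Y]/J$ at the origin. Consequently, for a form $P$ of degree $d$, we have $P(z)\in\mathfrak m^j$ if and only if $P(1,Y)\in J+(Y)^j$. These linear conditions on $P$ are defined over $k$. Each space $\mathfrak m^j\cap(\mathbf K\otimes V^d)$ is thus spanned by bounded vectors, and the Claim follows.

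Now let $U\subset\mathbf K$ be a system over $F'$, of dimension $m$. We must prove (3) for its inclusion.

We first arrange that all the families $B_v$ span the same space $U_0$ over $F$. Let $U_1$ be the $F$-span of $B_0$ and put $U_0=V^cU_1$. For large $c$, each generator $b\in B_v$, $v\in S$, has a multiple $ab\in U_0$ with $a\in F'^*$. We make three changes.

* Replace such a $b$ by $ab$, adding $\nu_v(a)$ to its weight.
* Add to each $B_v$, $v\in S$, an $F$-basis of $U_0$, with weights so large that heights of points and the degree are unaffected.
* Replace $B_0$ by its products with the corresponding generators of $V^c$. This adds a constant $\kappa$ to the heights of points and subtracts $m\kappa$ from the degree.

None of these changes alters the left side of (3). Let $\eta$ be the new height of the inclusion. Then $U_0$ is a system over $F$ whose inclusion has height $\eta$. The space $\mathbf K\otimes_{F'}U$, with its norms, is the quotient of $E=\mathbf K\otimes_FU_0$ by a subspace $Z$.

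Consider the system $U_d=V^dU_0$ over $F$. Its inclusion has height $\eta$, so
$$\deg U_d\ge-\eta\dim_FU_d.\tag5$$
If $u_1,\dots,u_m$ is an $F'$-basis of $U$, then $aU_0\subset\sum_iV^{c'}u_i$ for some $a\in F'^*$ and some $c'$. Hence
$$\dim_FU_d\le mN_{d+c'}=(m+o(1))N_d\qquad(d\to\infty).\tag6$$

With the basis of the Claim, filter $\mathbf K\otimes_FU_d$ by the subspaces $\sum_{i\ge j}f_iE$. Multiplication by $f_j$ maps $E$ onto the $j$-th graded piece $Q_j$. Let $Z_j$ be its kernel. We assert that $Z_j\subset Z$.

Indeed, all these spaces lie in the free $\mathcal A$-module $\mathbf K\otimes_FU$, whose reduction modulo $\mathfrak m$ is $\mathbf K\otimes_{F'}U$. Suppose that $f_js=\sum_{i>j}f_is_i$ with $s,s_i\in E$, and let $e$ be the order of $f_j$. Reduce modulo $\mathfrak m^{e+1}$. Only the $f_i$ of order $e$ survive, and their classes are independent. So $s$ vanishes modulo $\mathfrak m$, that is, $s\in Z$.

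It follows that $\dim Q_j\ge m$, with equality only if $Z_j=Z$. By (6), $\dim U_d=(m+o(1))N_d$, and $Z_j=Z$ for all but $o(N_d)$ indices $j$.

Since $\operatorname{ht}(f_j)\le0$, we have $\deg Q_j\le\deg(E/Z_j)$. When $Z_j=Z$, the right side is $\deg U$. In any case $E/Z_j$ has a basis among the images of a fixed basis of $E$, so its degree is bounded above independently of $j$ and $d$. Summing over $j$,
$$\deg U_d\le N_d\deg U+o(N_d).$$
Compare this with (5), divide by $N_d$ and let $d\to\infty$. We obtain $\deg U\ge-m\eta$, as required. $\square$

We single out a simple case of equality. Call $t\in\mathbf K$ *integral* if $\nu_0(1,t)=0$. The integral elements form a $k$-algebra, and an integral element with $\nu_v(t)\le0$ for all $v\in S$ lies in $k$.

Call $t$ *tight* over $F$ if it is integral and there are $y_v\in F$ and $\rho_v\in\mathbf R$ with
$$\nu_v(t-y_v)\le\rho_v\quad(v\in S),\qquad\sum_{v\in S}\rho_v=0.$$
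Let $\Pi_d$ be the system of polynomials of degree $\le d$ over $F$, with $B_0=(X^i)_{i\le d}$ and $B_v=((X-y_v)^i)_{i\le d}$, the weights being $i\rho_v$. Its degree is $0$, and evaluation at $t$ has height $0$. By Theorem 2(ii) applied to $\Pi_1$, if $F$ is a Schmidt field then so is $F(t)$.

Sequences of $S$-units and elements of $k$ are tight over every $F$, with $y_v=0$. In particular $k$ is a Schmidt field.

*Proof of Theorem 1.* We may enlarge $S$, using the coordinate forms at the new places. So we assume that $S$ contains the archimedean places and that the initial terms of the chain are $S$-units.

Suppose the conclusion false, and enumerate all the linear forms $M_1,M_2,\dots$ with polynomial coefficients. We can find $n_1<n_2<\dots$ and solutions $\mathbf z(n_N)$ of (2) such that, for each $j\le N$, either $M_{j,n_N}=0$ or $M_{j,n_N}(\mathbf z(n_N))\ne0$. Normalize one coordinate of $\mathbf z$ to $1$. Take an ultrafilter containing $\{n_N\}$, and put $T(n)=n+h(\mathbf z(n))$ on this set.

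The coordinates of $\mathbf z$ then lie in $\mathbf K$ and are linearly independent over $K(\mathbf x)$. Take for $U$ the space of linear forms over $K(\mathbf x)$, with $B_0$ the coordinate forms and $B_v=(L_{vi})_i$, the weights being $\nu_v(L_{vi}(\mathbf z))$. Inequality (2) gives $\deg U+m\operatorname{ht}(\mathbf z)\le-\epsilon$. So it suffices to show that $K(\mathbf x)$ is a Schmidt field.

The initial terms are tight, so they generate a Schmidt field, which is stable under $G$. Let $F$ be a $G$-stable Schmidt field containing the terms listed so far, and let a step append $\mathbf y\in\mathbf Z^m$.

We first adjoin the ratios $y_i/y_j$. If the $y_i$ are linearly dependent over $F$, then $m=2$ and the ratios already lie in $F$. Otherwise we define a system on the linear forms over $F$. At an archimedean place $v$, induced by $\sigma\in G$, take the forms $\sigma^{-1}\Lambda_i$, with weights $\nu_v((\sigma^{-1}\Lambda_i)(\mathbf y))$. Elsewhere take the coordinate forms, with weight $0$. Then $\operatorname{ht}(\mathbf y)=0$, and the degree is $\le0$ by (1). So equality holds in (3). In both cases $F_1=F(y_i/y_j)$ is a Schmidt field.

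It remains to adjoin a nonzero coordinate $q$ of $\mathbf y$. If $q\notin F_1$, consider $F_1+F_1q$ with $B_0=(1,y_1,\dots,y_m)$ and $B_v=(1,q)$, the weights being $0$ and $\nu_v(q)$. The inclusion has height $0$. As $\mathbf y$ is primitive, the degree is
$$\sum_{v\in S}\nu_v(q)-\nu_0(y_1/q,\dots,y_m/q)=\sum_{v\in S}\nu_v(q)+\nu_0(q)=0.$$
Hence $F(\mathbf y)$ is a Schmidt field. It is again $G$-stable, and we conclude by induction on the number of steps. $\square$

*Proof of Corollary 1.* Let $S$ consist of the archimedean places. At the place induced by $\sigma$ take the forms $Y_1-\sigma^{-1}(\xi)Y_2$ and $Y_2$. For a fraction in lowest terms, the left side of (2) equals $q|q\xi(n)-p|/H(p,q)^2$. Since $H(p,q)\le qe^{O(n)}$, Theorem 1 applies with a smaller $\epsilon$. $\square$

For the other corollaries we describe the fields obtained by adjoining tight elements. With $y_v,\rho_v$ as above, and for $f=\sum a_i(X-y_v)^i\in F[X]$, put $g_v(f)=\max_i(\nu_v(a_i)+i\rho_v)$.

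**Lemma 3.** *Let $t$ be tight over a Schmidt field $F$.*

*(i) If $t$ is transcendental over $F$, then $\nu_v(f(t))=g_v(f)$ for all $v\in S$ and $f\in F[X]$.*

*(ii) If $t$ is transcendental over $F$ and $f_1,\dots,f_l\in F[X]$ have no common factor, then $\nu_0(f_1(t),\dots,f_l(t))$ equals the value of $\nu_0$ on the family of all their coefficients.*

*(iii) If $t$ is algebraic over $F$, its monic minimal polynomial $P$ has integral coefficients, and $g_v(P)=\rho_v\deg P$ for all $v\in S$.*

*Proof.* In (i) and (ii) the inequalities $\le$ are clear.

(i) Let $f\ne0$ have degree $d$, and let $i$ attain the maximum in $g_v(f)$. In the family $B_v$ of $\Pi_d$, replace $(X-y_v)^i$ by $f$, with weight $\nu_v(f(t))$. Evaluation at $t$ still has height $\le0$, and the degree becomes $\nu_v(f(t))-g_v(f)$. Now apply (3).

(ii) Let $a$ be the largest degree of the $f_i$, and $\gamma$ the value of $\nu_0$ on their coefficients. For large $d$ the polynomials $X^jf_i$, $j\le d-a$, span $\Pi_d$. Take them as $B_0$, and let $\delta_d$ be the degree of the resulting system. Evaluation at $t$ has height $\eta=\nu_0(f_1(t),\dots,f_l(t))$, so $\delta_d+(d+1)\eta\ge0$.

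Fix $n$ and $w\notin S$, and let $\mathcal O$ be the valuation ring of an algebraic closure of $K_w$. Choose $\theta\in\mathcal O$ and $i$ such that $|f_i(\theta)|_w$ is the largest absolute value of a coefficient of $f_1,\dots,f_l$. The $\mathcal O$-module spanned by the generators for $d+1$ contains $f_i$ and the products of $X-\theta$ with the generators for $d$. Moreover, in the monomial bases,
$$\det\big((X-\theta)b_0,\dots,(X-\theta)b_d,f_i\big)=\pm f_i(\theta)\det(b_0,\dots,b_d).$$
So the largest maximal minor is multiplied by at least $|f_i(\theta)|_w$ on passing from $d$ to $d+1$. Summing over $w$ gives $\delta_{d+1}\le\delta_d-\gamma$. Letting $d\to\infty$, we get $\eta\ge\gamma$.

(iii) Let $d=\deg P$. The quotient system $\Pi_d/FP$ has degree $-\operatorname{ht}(P)$, and evaluation at $t$ is an injective point of height $0$. Hence $\operatorname{ht}(P)\le0$. But $\operatorname{ht}(P)$ is the sum of the numbers $g_v(P)-d\rho_v$ and of $\nu_0$ of the coefficients of $P$. As $P$ is monic, all these numbers are $\ge0$, so they all vanish. $\square$

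We record a useful observation. Suppose that $k\subset F$ and that all $\rho_v=0$.

$(*)$ *If a monic $P\in F[X]$ of degree $d\ge1$ has integral coefficients and $g_v(P)=0$ for all $v\in S$, then $t\in F$.*

Indeed, write $P=X^d-dt'X^{d-1}+\cdots$. The coefficient of $(X-y_v)^{d-1}$ is $d(y_v-t')$, so $\nu_v(t-t')\le0$ for all $v\in S$. Since $t-t'$ is integral, it lies in $k$.

**Lemma 4.** *Let $u_1,\dots,u_s\in\mathbf K$ be sequences of $S$-units whose vectors $(\nu_v(u_i))_{v\in S}$ are linearly independent over $\mathbf Q$. Put $F_j=k(u_1,\dots,u_s,t_1,\dots,t_j)$, where each of $t_1,\dots,t_r$ satisfies $t_j\notin F_{j-1}$ and is tight over $F_{j-1}$, with all $\rho_v=0$ and with $y_v=0$ for finite $v$. Then $F_r$ is a Schmidt field and the $u_i,t_j$ are algebraically independent over $k$. Further, with $A=k[u_1^{\pm1},\dots,u_s^{\pm1},t_1,\dots,t_r]$:*

*(a) For $v\in S$, the group $\nu_v(F_r^*)$ is generated by the $\nu_v(u_i)$.*

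*(b) Let $v\in S$ and $f\in A$. If $v$ is finite, or if $f$ involves no $t_j$, then $\nu_v(f)$ is the maximum of $\nu_v(u^{\mathbf a})$ over the monomials $u^{\mathbf a}t^{\mathbf j}$ occurring in $f$.*

*(c) If $f_1,\dots,f_l\in A$ have no common factor, then $\nu_0(f_1,\dots,f_l)=0$.*

*(d) Every integral element of $F_r$ lies in $A$.*

For $r=0$, parts (b) and (c) correspond to results of [E], [L] and [GW].

*Proof.* Adjoin the generators to $k$ one at a time. They are tight, so all the fields obtained are Schmidt fields. As long as the generators are transcendental, (a) and (b) follow by induction from Lemma 3(i), and (c) from Lemma 3(ii) and Gauss's lemma. By Lemma 3(iii) and $(*)$, each $t_j$ is transcendental over $F_{j-1}$.

At each such stage, *a nonzero $f$ in the ring with $\nu_0(f)=0$ is of the form $cu^{\mathbf a}$, $c\in k$.* To see this, note that $\sum_{v\in S}\nu_v(f)=0$ by the product formula. Suppose first that $f$ involves no $t_j$. By (b), the vector $(\nu_v(u^{\mathbf a}))_v$ of each of its monomials is at most that of $f$, and it has the same sum. So these vectors all coincide, and there is only one monomial.

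Otherwise let $t_j$ be the last variable occurring in $f$, with leading coefficient $f_0$. We have $\nu_v(f)\ge\nu_v(f_0)$ by Lemma 3(i), and $\sum_{v\in S}\nu_v(f_0)\ge0$ because $f_0$ is integral. So equality holds throughout, and by induction $f_0=cu^{\mathbf a}$. Then $(*)$ applies to $f/f_0$ and gives $t_j\in F_{j-1}$, which is excluded.

Now suppose that $u_i$ is the first generator algebraic over its predecessors, with minimal polynomial $P$ of degree $d$. By Lemma 3(iii), $P(0)/u_i^d$ is integral and has all $\nu_v\le0$, so it lies in $k^*$. Thus $u_i^d=f/g$ with coprime Laurent polynomials $f,g$ in $u_1,\dots,u_{i-1}$. As $u_i$ is an $S$-unit, (c) gives $\nu_0(f)=\nu_0(g)=0$. So $f$ and $g$ are monomials, contrary to the independence of the vectors. Hence all the generators are algebraically independent.

Finally, if $f,g\in A$ are coprime and $f/g$ is integral, then $\nu_0(g)=\nu_0(f,g)=0$. So $g$ is a unit of $A$, which proves (d). $\square$

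Lemma 4 applies to any finite set of bracket expressions, as follows. Take $T(n)=n$, and let $K$ contain the constants and the roots. Let $\Gamma\subset K^*$ be a finitely generated $G$-stable group containing the roots, and choose $S$ so that $\Gamma$ consists of $S$-units. Put $u_i=a_i^n$, where $a_1,\dots,a_s$ is a basis of $\Gamma$ modulo torsion. The vectors $(\nu_v(u_i))_v$ are independent by Kronecker's theorem, and $F_0$ is $G$-stable.

If $\chi$ is a real element of a $G$-stable field, then $\lfloor\chi\rfloor$ is tight over this field. We take all $\rho_v=0$, with $y_v=\sigma^{-1}\chi$ at the place induced by $\sigma$ and $y_v=0$ at finite places. Adjoining the successive integer parts, and omitting those already in the field, we reach a field $F_r$ as in the lemma which contains the given expressions.

*Proof of Corollary 2.* Let $v$ be the place given by the inclusion $K\subset\mathbf C$.

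(i) Let $\Gamma$ be generated by the roots and their conjugates. Choose an ultrafilter along which $|\varphi(n)|^{1/n}$ tends to the given limit point, and apply Lemma 4(a).

(ii) Take $\xi\in K$ and $\Gamma\subset\mathbf Q^*$, so that the $u_i$, $t_j$ and $y_v$ are fixed by $G$. We claim that $\nu_v(f-\xi g)=\nu_v(f,g)$ for all $G$-invariant $f,g\in F_r$. Multiplying by the norm of a common denominator, we may assume that $f,g\in A$.

If $r=0$, the coefficients of $f$ and $g$ are sequences of rational numbers. So no monomial cancels in $f-\xi g$, and (b) applies. If $r>0$, expand $f$ and $g$ in powers of $t_r-y_v$. The coefficients are invariant elements of $F_{r-1}$, and the claim follows by induction from Lemma 3(i).

Taking $f=\varphi$ and $g=1$, we get $\nu_v(\varphi-\xi)\ge0$ along every ultrafilter, which is the assertion. $\square$

*Proof of Corollary 3.* The ring $\mathcal E$ is the polynomial ring over $\mathbf Q$ in the sequences $p^n$, $p$ prime. Write $\alpha=\gamma\alpha'$ and $\beta=\gamma\beta'$, where $\alpha',\beta'$ are coprime in $\mathcal E$ and have integer coefficients, and $\gamma(n)>0$ for large $n$. The equation becomes
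$$\varphi\alpha'+\psi\beta'=g,\qquad g(n)=\gcd(\alpha'(n),\beta'(n)).\tag7$$
The ideal $(\alpha,\beta)$ is principal if and only if $(\alpha',\beta')=\mathcal E$.

Suppose first that $(\alpha',\beta')=\mathcal E$. Then $\lambda\alpha'+\mu\beta'=D$ for a positive integer $D$ and power sums $\lambda,\mu$ with integer coefficients. So $g(n)$ divides $D$. On some infinite set of $n$, $g$ is constant and there are fixed integers $a,b$ with $a\alpha'(n)+b\beta'(n)\equiv g\pmod D$. Put $\zeta=(g-a\alpha'-b\beta')/D$. Then $\varphi=a+\lambda\zeta$ and $\psi=b+\mu\zeta$ are integers on this set and satisfy (7).

Conversely, suppose that (7) holds with integer values on an infinite set, and take an ultrafilter containing it. Let $\Gamma$ also contain the primes dividing the roots of $\alpha',\beta'$. Apply Lemma 4 first to the sequences $p^n$ for these primes, with $r=0$. By (c), $\nu_0(\alpha',\beta')=0$. By (b), $\nu_v(\alpha',\beta')=0$ for finite $v\in S$, since no variable $p^n$ divides both $\alpha'$ and $\beta'$. Hence $g\in k^*$.

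Next apply the lemma to $\Gamma$ and $\varphi,\psi$. These two sequences have integer values, so they lie in $A$ by (d). By (b), in each of their monomials $a^nt^{\mathbf j}$ the number $a\in\Gamma$ is an algebraic integer.

Delete all monomials except those for which $\mathbf j=0$ and $a$ is a positive rational number, up to a root of unity. This operation commutes with multiplication by $\alpha'$ and $\beta'$. It therefore turns (7) into an identity $\varphi'\alpha'+\psi'\beta'=g$, where $\varphi',\psi'$ are polynomials over $k$ in the $p^n$. Apply to the coefficients a $\mathbf Q$-linear map $k\to\mathbf Q$ sending $g$ to $1$. We obtain $1\in(\alpha',\beta')$. $\square$

*Proof of Corollary 4.* Put $u=b^n$ and $t=\lfloor u\xi\rfloor$. If the assertion fails, then for infinitely many $n$ there is a convergent $p/q$ to $t/u$ with
$$0<q\,|qt-pu|\le ue^{-\epsilon n}.\tag8$$
Take an ultrafilter containing these $n$.

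We have $t\notin k(u)$. Otherwise $t\in k[u^{\pm1}]$ by (d). For each $\sigma\in G$ we have $\nu_v(t-\sigma^{-1}(\xi)u)\le0$ at the corresponding place, so by (b) the coefficient of $u$ in $t$ equals $\sigma^{-1}(\xi)$. This would make $\xi$ rational.

So Lemma 4 applies to $F=k(u,t)$. Take the forms $uY_1-tY_2$ and $Y_2$ at the archimedean places, weighted by their sizes at $(p,q)$, and the coordinate forms elsewhere. Then (8) contradicts (3) unless $p/q\in F$.

Write $p/q=f/g$ with $f,g$ coprime in $k[u,t]$ and one coefficient of $g$ equal to $1$. Then $f$ and $g$ are fixed by $G$, so $c=q/g$ is a sequence of rational numbers. At every finite place $w$ we have $|c|_w^{-1}=\max(|f|_w,|g|_w)$. Hence $1/c$ is integral, and (b) and (c) give $\nu_0(c)=0$ and $\nu_v(c)=0$ for finite $v\in S$. As $c$ is rational, the product formula gives $\nu_v(c)=0$ at the archimedean places as well. Thus $c\in k$, and $p,q\in k[u,t]$.

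The nonzero integer $z=qt-pu$ therefore lies in the ideal $(u,t)$ of $k[u,t]$. For archimedean $v$, (8) gives $\nu_v(z)<\nu_v(u)$, so $\nu_v(z)\le0$ by (a). Hence $z\in k^*$, which is impossible in a proper ideal. $\square$

**Final remarks.** (a) The way in which a chain is built matters, and Theorem 1 may fail for a part of a chain. Let $t=\lfloor(9/2)^n\rfloor$. Then $|t/9^n-1/2^n|<9^{-n}$. On the other hand, parts (b) and (d) of Lemma 4 show that $t\notin k(2^n,3^n)$, so $2^n,3^n,t$ are algebraically independent. Hence $2^n$ is not a fixed rational function of $9^n$ and $t$ on any infinite set, and Corollary 1 fails for the list $(9^n,t)$.

(b) The results inherit the ineffectivity of the Subspace Theorem. In particular, Corollary 3 gives no rate of growth for the number of operations. The problem of an explicit lower bound in Pourchet's theorem, raised at the end of [CZ1], is not solved here.

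(c) We do not know whether the set of limit points in Corollary 2(i) is always finite.
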